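\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Almost every odd symmetric IET is prime]{Almost every symmetric exchange of an odd number $d\geq 5$ of intervals is prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-0.25in}

\section{Introduction and main results}

One of the first things to ask about an object is whether it has any quotients. When the object comes in a family, one would like to know the answer for most members. For a probability measure preserving transformation, a quotient is a \emph{factor}, that is, an invariant sub-$\sigma$-algebra. The transformation is \emph{prime} if its only factors, up to null sets, are the trivial $\sigma$-algebra and the whole one.

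An \emph{interval exchange transformation} (IET) $T$ cuts $I=[0,1)$ into $d$ intervals with lengths $\lambda=(\lambda_a)$ and reorders them by a permutation $\pi$, which we always take to be irreducible. It preserves Lebesgue measure $\mu$. ``Almost every IET'' refers to Lebesgue measure on the vectors $\lambda$. The standard suspension \cite{Y} realizes $T$ as the first return map of the vertical flow on a translation surface $M$, in which $I$ is a horizontal segment from a singularity $P$ to a singularity $Q$. A singularity of cone angle $2\pi(k+1)$ has \emph{order} $k$, and marked points, of order $0$, are allowed. The permutation is of \emph{type W} if $P\neq Q$. These are the permutations for which Veech proved that almost every IET is weakly mixing \cite{V2}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\pi$ be of type W, and assume that either
\begin{enumerate}[label=(\roman*)]
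\item $P$ and $Q$ have odd order and all other singularities have even order, or
\item up to marked points, $M$ lies in a hyperelliptic component $\mathcal H^{hyp}(k,k)$ with $k\geq1$, and $P,Q$ are its two zeros.
\end{enumerate}
Then almost every IET with permutation $\pi$ is prime. In particular, for every odd $d\geq5$, almost every IET with permutation $(d,d-1,\dots,1)$ is prime.
\end{thm}

The symmetric permutation on $d=2k+3$ letters satisfies (ii); see \cite{KZ,Y}.

The problem goes back to Veech \cite{V1}, who introduced simplicity as a way to prove primeness and asked whether almost every IET is simple. Chaika and Eskin \cite{CE} showed that almost every 3-IET is not simple. They asked whether it is nevertheless prime, and what happens for other permutations. Prime 3-IETs are known in families of measure zero \cite{FHZ}, but we know of no published permutation for which almost every IET is prime. The usual route, through minimal self-joinings, is closed because almost every IET is rigid \cite{V2}. We remark that the typical measure preserving transformation, in the sense of Baire, is not prime \cite{Ag}. We do not decide simplicity here, and we do not treat permutations outside (i) and (ii).

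\begin{defin}
For $f\in L^1(\mu)$ let $D_f(n)=\|f\circ T^n-f\|_1$. Integers $n_1,n_2,\dots$ form a \emph{rigidity sequence for $f$} if $D_f(n_i)\to0$. They form a \emph{rigidity sequence for $T$} if this holds for every $f$.
\end{defin}

The orbit segment from $p$ to $T^gp$ has \emph{length} $g$ and \emph{displacement} $T^gp-p$. Its \emph{arc} is the closed interval with endpoints $p$ and $T^gp$. Following the vertical flow and then returning along the arc gives a closed curve in $M$.

\begin{defin}
A \emph{loop} is an orbit segment of positive length that meets its arc only at its two ends, so that its curve is simple. Two loops are \emph{twins} if their curves are disjoint, their displacements are equal, and their lengths are different.
\end{defin}

\begin{prop}\label{prop:twins}
If $\pi$ is as in Theorem \ref{thm:main}, then almost every $T$ has no twins.
\end{prop}

\begin{prop}\label{prop:rigid}
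Let $\pi$ be of type W. For almost every $T$ with no twins, each rigidity sequence for a bounded nonconstant function is a rigidity sequence for $T$.
\end{prop}

Our starting point is the idea of Chaika and Davis \cite{CD}, who refined Katok's theorem \cite{Ka} by showing that an IET has partial rigidity times at \emph{every} scale. They used this to rule out the thick windows of mixing times that the typical transformation has. We use it to force long windows that contain no almost period of a given function (Lemma \ref{lem:promote}). As a result, two orbits that the function cannot distinguish shadow each other at most scales. They may still slip in time by passing on different sides of $P$ and $Q$. Controlling these slips, in Section \ref{sec:balanced}, is the main new step, and it is where we need the absence of twins.

The following deduction adapts King's proof that proper factors of rank one maps are rigid \cite{Ki}. Chaika and Kra \cite{CK} also approach primeness through rigid factors.

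\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:twins} and \ref{prop:rigid}]
By \cite[Theorem 1.4]{V2}, for almost every $T$ there are intervals $J_q$ and integers $W_q\to\infty$ such that $J_q,\dots,T^{W_q-1}J_q$ are disjoint intervals of total measure $1-o(1)$, and $\mu(T^{W_q}J_q\,\triangle\, J_q)=o(\mu(J_q))$. So, off a set of measure $o(1)$, orbits climb this tower cyclically for $2W_q$ steps. For two such points let $n_q(x,y)\in[0,W_q)$ be the level of $y$ minus the level of $x$, modulo $W_q$. For other pairs put $n_q=0$. If $\psi$ is continuous on $[0,1]$, then uniformly for such points
$$D_\psi(n_q(x,y))=\frac1{W_q}\sum_{0\le i<W_q}|\psi(T^ix)-\psi(T^iy)|+o(1).$$
Hence, for every self-joining $\nu$,
\begin{equation}\label{eq:king}
\lim_{q\to\infty}\int D_\psi(n_q)\,d\nu=\int|\psi(x)-\psi(y)|\,d\nu .
\end{equation}
By approximation this holds for all $\psi\in L^1(\mu)$.

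Let $\nu$ be the relatively independent joining over a nontrivial factor, and let $f$ be a bounded nonconstant function measurable for that factor. By \eqref{eq:king}, $D_f(n_q)\to0$ in $\nu$-measure. By the two propositions, the same is true for $\psi(x)=x$. Then \eqref{eq:king} shows that $\nu$ is carried by the diagonal, so the factor is the whole $\sigma$-algebra.
\end{proof}

\section{Proof of Proposition \ref{prop:twins}}\label{sec:twins}

We first recall some standard facts \cite{V2,Y}. Assume that the entries of $\lambda$ are rationally independent, so that $T$ is minimal. We ignore the orbits of the endpoints of the exchanged intervals. There is an antisymmetric integer matrix $\Omega$ with $Tx=x+(\Omega\lambda)_a$ on the interval $a$. The \emph{visit vector} $c\in\Z^d$ of a segment counts its visits to the $d$ intervals, omitting its last point. Its displacement is $\ip{\Omega\lambda}{c}$.

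Let $K=\ker\Omega$. Visit vectors identify $\Z^d$ with the first homology of $M$ minus its singularities, and $K$ is spanned by the small circles around the singularities. So for two segments the following are equivalent: their displacements agree; their visit vectors agree modulo $K$; their curves are homologous in $M$. The space $K$ contains no nonzero nonnegative vector, because it is orthogonal to the vector of return times of the flow. In type W the circle around $P$ crosses $I$ once. With a suitable orientation it gives a vector $\zeta\in K\cap\Z^d$ whose entries sum to $1$.

\begin{proof}[Proof of Proposition \ref{prop:twins}]
Suppose $u,u'$ are twins. Their curves are disjoint, simple, homologous and nonzero in homology. So they cut $M$ into two pieces, each bounded by both curves. The difference of their lengths is, up to sign, the intersection number of $u-u'$ with $I$. Thus $P$ and $Q$ lie in different pieces. Tilting the vertical parts slightly, we may take both curves to be smooth and transverse to the vertical flow.

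A piece of genus $\gamma$ has Euler characteristic $-2\gamma$. By the Poincar\'e--Hopf theorem, the orders of the singularities in it sum to $2\gamma$. This is impossible in case (i).

In case (ii), forget the marked points. Cut $M$ along $u$ and $u'$ and insert annuli that the vertical flow crosses in times $s^2$ and $s$. This deforms $M$ continuously within its stratum, so the surface stays hyperelliptic. For large $s$ we obtain parallel maximal cylinders $C,C'$ homotopic to $u,u'$. They are distinct because each piece contains a zero. The cylinder $C$ has more than half of the total area, and $C'$ has more than half of what remains. So the hyperelliptic involution preserves both. It has two fixed points on each core curve and exchanges the two sides of that curve. It therefore exchanges the two pieces and has exactly four fixed points. But in genus at least $2$ it has at least six.
\end{proof}

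\section{Proof of Proposition \ref{prop:rigid}}

From now on $\pi$ is of type W, $T$ is typical, and $f$ is bounded and nonconstant. The full measure set of $T$ that we use will not depend on $f$. The function $D_f$ is even and subadditive. By weak mixing, $D_f(n)>0$ for $n\neq0$.

Notation: $x_i=T^ix$. For a vector, $|v|$ is the $\ell^1$ norm, and $\|A\|$ is the associated operator norm. For an interval, $|J|$ is its length.

We use Rauzy--Veech induction. Fix a closed Rauzy path $\gamma_*$ at $\pi$ whose matrix $A_*$ has all entries at least $2$, and such that no proper prefix of $\gamma_*$ is also a suffix (see \cite{AGY}). Let $T_k:I_k\to I_k$, $k\geq0$, be the successive induced maps at which the Rauzy path of $T$ begins a copy of $\gamma_*$. Their length vectors and return times satisfy
$$\lambda^{k-1}=A_k\lambda^k,\qquad h^k=A_k^th^{k-1}.$$
Put $H_k=\max_ah^k_a$ and $w_k=\log(1+4\|A_k\|)$. We use the following facts.

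\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} There is a probability measure, equivalent to Lebesgue measure on the possible $\lambda^0/|\lambda^0|$, for which $(A_k)$ is stationary and ergodic and $w_1$ is integrable. There is $c>0$ such that $\Pr(\mathsf{uv})\geq c\Pr(\mathsf u)\Pr(\mathsf v)$ for all finite words $\mathsf u,\mathsf v$ in the possible matrices. See \cite[Lemma 2.1]{AF} and \cite{Z}.
\item\label{R2} Each $A_k$ is $A_*$ times a nonnegative integer matrix. So $\lambda^k$ has comparable entries, as does each column of $A_k$, and
$$\lambda^k_a\asymp|I_k|\asymp H_k^{-1},\qquad 2H_{k-1}\leq h^k_a\leq\|A_k\|H_{k-1},\qquad \lambda^{k-1}_a\geq2|I_k|.$$
In particular $I_k$ lies in the first interval of $T_{k-1}$.
\item\label{R3} The matrix $A$ of a closed path at $\pi$ satisfies $A^t\Omega A=\Omega$. It permutes the circles around the singularities and fixes $\zeta$. So $\ip{h^k}{\zeta}=1$, and the restriction of $h^k$ to $K$ takes finitely many values \cite{V2,Y}.
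\item\label{R4} The transposes of these matrices have no common invariant subspace in $K^\perp$ other than $0$ and $K^\perp$. This follows from the twisting property of Avila and Viana \cite{AV}.
\end{enumerate}

The Rokhlin towers over the $d$ intervals of $T_k$ are the \emph{$k$-towers}, and their floors are the \emph{$k$-levels}. A \emph{$k$-step function} is one that is constant on $k$-levels. Step functions are dense in $L^1(\mu)$. Let $\ell_k(x)$ be the height of $x$ in its $k$-tower, and let $\beta_k(x)=T^{-\ell_k(x)}x$ be its base point. Let $\sigma_k(x)$ be the visit vector of the $T_{k-1}$-orbit from $\beta_k(x)$ to $\beta_{k-1}(x)$. It depends only on the $k$-level of $x$, and
\begin{equation}\label{eq:digits}
|\sigma_k(x)|\leq\|A_k\|,\qquad \ell_k(x)=\ip{h^{k-1}}{\sigma_k(x)}+\ell_{k-1}(x).
\end{equation}

\begin{lem}\label{lem:basic}
\begin{enumerate}[label=(\alph*)]
\item If $0\leq r\leq H_{k-2}$, then the $k$-level of $x$ determines the $(k-1)$-level of $x_r$.
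\item If $0<|r|\leq H_{k-2}$, then $|x_r-x|\geq2|I_{k+1}|$.
\item If $B$ is a union of $k$-levels, then an orbit segment of length at least $H_{k+1}$ spends a proportion $O(\mu(B))$ of its time in $B$.
\end{enumerate}
\end{lem}

\begin{proof}
An orbit that leaves the top of a $k$-tower enters the first $(k-1)$-tower, whose height exceeds $H_{k-2}$. This gives (a). For $0<r\le H_{k-2}$ it follows that $T^r$ translates each $k$-level. It moves the level off itself, since $r$ is less than the height of any $k$-tower. With \ref{R2} this gives (b). The columns of $A_{k+1}$ and the vector $\lambda^k$ have comparable entries, so the proportion of any $(k+1)$-tower that lies in $B$ is $O(\mu(B))$. This gives (c).
\end{proof}

Using \ref{R2}, fix $L_*$ so that for all large $j$,
\begin{equation}\label{eq:Lstar}
2|I_{j-L_*+3}|>1000/H_{j-1}.
\end{equation}

The proof of Proposition \ref{prop:rigid} rests on two statements. The first says that orbits which a step function cannot distinguish occupy the same towers.

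\begin{prop}\label{prop:towers}
For every $\delta>0$ there are constants $C,L$ and sets $B_l$, each a union of $(l+L)$-levels, such that
$$\limsup_{j\to\infty}\frac1j\sum_{l\leq j}w_l\,\mu(B_l)\leq\delta$$
and the following holds. Let $\phi$ be an $(l-1)$-step function and let $x,y\notin B_l$. Suppose that
$$\max_{1\leq N\leq H_{l+L}}\frac1N\sum_{0\le i<N}|\phi(x_i)-\phi(y_i)|\leq\epsilon<D_\phi(1)/C.$$
Then $x$ and $y$ lie in the same $(l-1)$-tower, $\sigma_l(x)=\sigma_l(y)$, and $D_\phi(\ell_{l-1}(y)-\ell_{l-1}(x))\leq C\epsilon$.
\end{prop}

The second says that an almost period moves two such orbits in the same way. Given $\phi$, call $x,y$ \emph{$\kappa$-close} if the average of $|\phi(x_i)-\phi(y_i)|$ over every interval of integers containing $0$ is at most $\kappa$. An \emph{$s$-connector} is a closed interval, possibly a point, with endpoints $p\in\{x_i:|i|\leq s\}$ and $q\in\{y_i:|i|\leq s\}$. Given $n$, it is \emph{balanced} if $T^nq-T^np=q-p$.

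\begin{prop}\label{prop:balanced}
Assume $T$ has no twins. For every $\eta_0>0$ there is $\kappa>0$ such that the following holds for each step function $\phi$ with $\|f-\phi\|_1\leq\kappa$ and all large $m$. Let $x,y$ lie on one orbit, and let $x,y,T^nx,T^ny$ be pairwise $\kappa$-close. Then for some $s\in[H_m,H_{m+L_*}]$, every family of disjoint $s$-connectors has at most $\eta_0s$ unbalanced members.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:rigid} assuming Propositions \ref{prop:towers} and \ref{prop:balanced}]
Let $\eta>0$. Choose $R$ so that $H_{m+L_*}\leq RH_m$ for a set of $m$ of lower density at least $\frac23$. Apply Proposition \ref{prop:towers} with $\delta$ so small that $B=\bigcup_{l=m-4}^{m+5}B_l$ has measure less than $\eta$ for a set of $m$ of lower density at least $\frac23$. Take $\kappa$ from Proposition \ref{prop:balanced} with $\eta_0=1/(4R)$, and decrease it so that $(C+2)\kappa<D_f(1)$.

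By the maximal ergodic theorem, there is a step function $\phi$ with $\|f-\phi\|_1\le\kappa$ such that the two-sided maximal function of $|f-\phi|$ is at most $\kappa/3$ off a set $B'$ of measure less than $\eta$. Fix a large $m$ with both properties above, and put $N=8H_m$.

Given $n$, write $x^a=T^{an}x$, and call $a\in[0,N]$ \emph{fine} if $x^a\notin B\cup B'$. If $D_f(n)$ is small enough, then for $x$ off a set of measure $O(\eta)$:
\begin{itemize}
\item $0$ and $1$ are fine, and at most $N/10$ indices are not fine;
\item $x^a$ and $x^b$ are $\kappa$-close whenever $a,b$ are fine.
\end{itemize}
The second property comes from the maximal ergodic theorem applied to the functions $|f\circ T^{an}-f\circ T^{bn}|$. Fix such an $x$ and let $\rho_a=\ell_{m+4}(x^a)$. By Proposition \ref{prop:towers} and \eqref{eq:digits}, the points with fine indices lie in one $(m+4)$-tower and satisfy $|\rho_a-\rho_b|\leq H_{m-5}\leq H_m/32$.

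We claim that if $a,a+q,b,b+q$ are fine, then
$$r=(\rho_{b+q}-\rho_b)-(\rho_{a+q}-\rho_a)$$
is zero. The tower has height at least $16H_m$. So there are more than $H_m/3$ integers $|i|\leq H_m/2$ for which $x^a,x^{a+q}$ can be moved $i$ steps, and $x^b,x^{b+q}$ can be moved $i'=i+\rho_a-\rho_b$ steps, without passing an end of the tower. The points $T^ix^a$ and $T^{i'}x^b$ share a level, so these pairs span disjoint $H_m$-connectors. By Proposition \ref{prop:balanced} with $qn$ in place of $n$, one of them is balanced. For this $i$, the points $z=T^ix^{a+q}$ and $T^{i'}x^{b+q}$ are within $|I_{m+4}|$ of each other, and the second shares a level with $T^rz$. Thus $|T^rz-z|\leq2|I_{m+4}|$, and Lemma \ref{lem:basic}(b) gives $r=0$.

We finish as in the linearity test of \cite{BLR}. For $q\leq N/2$ let $r_q$ be the common value of $\rho_{a+q}-\rho_a$ over fine pairs. If $q<N/2$ there is $a$ with $a,a+q,a+q+1$ all fine, so $r_{q+1}=r_q+r_1$. Hence $4H_m|r_1|=|r_{N/2}|\leq H_m$, and $r_1=0$. So $x$ and $T^nx$ lie in the same $(m+4)$-level. Since $\eta$ is arbitrarily small and $m$ is arbitrarily large, $T^n$ tends to the identity in measure as $D_f(n)\to0$.
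\end{proof}

\section{Proof of Proposition \ref{prop:towers}}

The first lemma is the form in which we use partial rigidity at every scale. The heights $h^{k+2}_a$ are partial rigidity times. A single almost period at a nearby scale turns all of them into almost periods, and a bounded combination of them equals $1$.

\begin{lem}\label{lem:promote}
Let $\phi$ be a $(k-1)$-step function and let $0\leq r\leq H_{k-2}$.
\begin{enumerate}[label=(\alph*)]
\item If $z_0,\dots,z_{N-1}$ visits every $k$-level, then
$$D_\phi(r)\leq|I_k|\sum_{0\le i<N}|\phi(z_{i+r})-\phi(z_i)|.$$
\item If $r>0$, then $D_\phi(1)\leq C_0(H_{k+2}/r)^2D_\phi(r)$, where $C_0$ depends only on $\gamma_*$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:basic}(a), $|\phi\circ T^r-\phi|$ is a $k$-step function. This gives (a).

For (b), write $h=h_a^{k+2}=qr+r'$ with $0\leq r'<r$, and let $N$ be the height of the first $(k+1)$-tower. If $z$ is in the base of the $(k+2)$-tower $a$, then $z$ and $z_h$ both lie in the base of the first $(k+1)$-tower. So $\phi(z_i)=\phi(z_{i+h})$ for $0\le i<N$, and (a) gives
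$$D_\phi(r')\leq|I_k|\sum_{0\le i<N}|\phi(z_{i+r'})-\phi(z_{i+h})|.$$
Integrating over $z$ we get $\lambda^{k+2}_aD_\phi(r')\leq|I_k|D_\phi(qr)$. Therefore
$$D_\phi(h)\leq q\,(1+|I_k|/\lambda_a^{k+2})\,D_\phi(r).$$
Now use \ref{R2} and $\sum_a\zeta_ah_a^{k+2}=1$.
\end{proof}

Using \ref{R1}, fix $0<\epsilon_0<\frac12$ so that almost surely, for all large $k$,
\begin{equation}\label{eq:eps0}
\prod_{(1-\epsilon_0)k<l\leq k}5\|A_l\|\leq2^{k/10}.
\end{equation}
Given $\delta_0\in(0,1)$, call a window $[i,k]$ with $(1-\epsilon_0)k\leq i<k$ \emph{exceptional} if there are $v_i,\dots,v_k\in\Z^d\setminus K$ with $|\ip{h^l}{v_l}|\leq3H_l$ for all $l$ and
\begin{equation}\label{eq:cost}
\log(1+|v_k|)+\sum_{l=i+1}^k\log(1+|v_{l-1}-A_lv_l|)\leq\delta_0(k-i).
\end{equation}
The next lemma is a counting argument of Erd\H{o}s--Kahane type, in the spirit of \cite{AF,AFS}.

\begin{lem}\label{lem:windows}
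There is $\delta_0$ such that, for almost every $T$, the upper density of the union of the exceptional windows of length at least $L_0$ tends to $0$ as $L_0\to\infty$.
\end{lem}

\begin{proof}
We first remove the dependence on $h^i$. In an exceptional window let $\bar h^i$ be the orthogonal projection of $h^i$ to $K^\perp$, and let $\bar h^l=A_l^t\bar h^{l-1}$. By \ref{R3}, $h^i-\bar h^i$ is bounded. By \eqref{eq:eps0} and \eqref{eq:cost}, both $|h^l-\bar h^l|$ and $|v_l|$ are $O(2^{k/10})$, while the entries of $h^l$ are at least $2^{k/2}$. So for large $k$, each $v_l$ has the following property:
\begin{equation}\label{eq:low}
v\in\Z^d\setminus K,\ \text{ and }\ |\ip{\bar h}{v}|\leq4\max_a\bar h_a\ \text{ for some positive }\bar h\in K^\perp.
\end{equation}
The existence of $v_i,\dots,v_k$ satisfying \eqref{eq:cost} and \eqref{eq:low} depends only on $A_{i+1},\dots,A_k$. We show that its probability is exponentially small in $L=k-i$. The lemma then follows from the ergodic theorem for the two-sided extension of $(A_k)$.

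Let $\xi$ be the Perron eigenvector of $A_*^t$. It lies in $K^\perp$, because $A_*$ has finite order on $K$. The matrix $A_*$ is a possible value of $A_k$, and for the matrix $A$ of any closed path, $A_*A$ is a product of possible values. So by \ref{R4} there are finitely many such products $E$ for which the vectors $E^t\xi$ span $K^\perp$.

Let $v\in\Z^d\setminus K$. Its projection $v'$ to $K^\perp$ has norm bounded below, and $|\ip{\xi}{Ev'}|\geq c|v'|$ for one of the $E$, with $c>0$ independent of $v$. By the Perron--Frobenius theorem, $A_*^mEv$ violates \eqref{eq:low} for all large $m$, uniformly in $v$. We obtain finitely many words, which we may take to have a common length $b$, such that each $v\in\Z^d\setminus K$ is sent by one of them to a vector violating \eqref{eq:low}.

Now fix $v_k$ and the differences $v_{l-1}-A_lv_l$, subject to \eqref{eq:cost}. Reveal $A_k,A_{k-1},\dots$ in blocks of length $b$. If $\delta_0$ is small, the differences all vanish in at least $L/(2b)-1$ blocks. By \ref{R1}, in each such block \eqref{eq:low} fails with conditional probability at least some $c_0>0$. So these data succeed with probability at most $(1-c_0)^{L/(2b)-1}$. For any $t>d$, the number of possible data is at most
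$$e^{t\delta_0L}\Big(\sum_{v\in\Z^d}(1+|v|)^{-t}\Big)^{L+1}.$$
Taking $t$ large and then $\delta_0$ small makes its exponential growth rate as small as we wish.
\end{proof}

The next proof uses a variant of the classical argument for Chacon's map \cite{dJ}: a word that matches itself on both sides of an insertion acquires a new period.

\begin{proof}[Proof of Proposition \ref{prop:towers}]
Fix letters $a,b$ with $\Omega_{ab}\neq0$, and let $e_a,e_b$ be the corresponding basis vectors. Let $T_k'$ be the map obtained from $T_k$ by following $\gamma_*$. The heights of its towers are comparable to $H_k$, and each of its towers passes through every $k$-level. Let $U,V$ be the heights of its towers $a,b$. Fix $N$ so that $W=NU+V$ satisfies $U+V\leq W/3$ for all $k$.

If the length vector of $T_k'$ were proportional to $Ne_a+e_b$, every itinerary would be a shift of $(a^Nb)^\infty$. Call $x$ \emph{regular} if the $T_k'$-itinerary of its base point agrees with such a shift for $4(N+1)$ steps. A regular point has a phase $\vartheta(x)\in\Z/W\Z$. For each $k$-step function $\phi$ there is a function $\Phi$ on $\Z/W\Z$ with
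$$\phi(x_i)=\Phi(\vartheta(x)+i)\qquad(0\leq i<2W).$$
Let $\delta'>0$ be small. For a nonempty open set of vectors $\lambda^k/|\lambda^k|$, the irregular points have measure less than $\delta'$. Call the corresponding $k$ \emph{special}. They have positive density.

Given $l$, let $k\geq l$ be the first special index. Discarding a set of $l$ of arbitrarily small upper density, we may assume that $k-l$ and $\|A_{l-1}\|,\dots,\|A_{k+2}\|$ are bounded. By Dirichlet's theorem there are bounded integers $p$ and $q\geq1$ with
$$r_0=|qV-pU|\leq H_{k-2}.$$
Here $r_0=|\ip{h^k}{v}|$, where $v=A_*(qe_b-pe_a)$ is bounded, and $v\notin K$ because $\Omega_{ab}\neq0$. Let $L_0$ be large. If $r_0\leq H_{k-L_0}$ and $k$ is large, then the vectors $A_{i+1}\cdots A_kv$ show that $[k-L_0,k]$ is exceptional. So by Lemma \ref{lem:windows}, after discarding another set of arbitrarily small upper density, we may assume that $H_{k+2}/r_0$ is bounded.

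For discarded $l$ put $B_l=I$. For the others, choose a constant $\theta>0$ with $\theta W\leq\delta'H_{l-2}$, and let $B_l$ consist of the irregular points and the points $x$ with $x_i\in I_{l-1}$ for some $0<i\leq\theta W$. Then $\mu(B_l)=O(\delta')$. By Lemma \ref{lem:basic}(a), $B_l$ is a union of $(l+L)$-levels for a constant $L$, which we also choose so that $W\leq H_{l+L}$. Since $w_1$ is integrable, the required average bound holds if $\delta'$ and the discarded density are small.

Let $x,y,\phi,\epsilon$ be as in the statement. Exchanging $x$ and $y$ if necessary, we have $\vartheta(y)-\vartheta(x)=r$ with $0\leq r\leq W/2$. Define $D_\Phi$ using the uniform measure on $\Z/W\Z$, so that $D_\Phi(r)\leq\epsilon$. The implied constants below depend only on the choices already made.

Suppose $r\geq\theta W$. Some multiple $jr$ with $j\le 1/\theta$ is congruent modulo $W$ to an integer $n\in[W/3,2W/3]$, and $D_\Phi(n)\leq\epsilon/\theta$. Choose the origin of phases so that $\Phi(i)=\Psi(i)$ for $0\leq i<NU$, where $\Psi$ is the function on $\Z/U\Z$ that lists the values of $\phi$ along the tower $a$. Both $[0,U)+n$ and $[(N-1)U,NU)+n-W$ lie in $[0,NU)$. So $D_\Psi(n)$ and $D_\Psi(n-W)$ are $O(\epsilon)$. Hence so are $D_\Psi(V)$ and $D_\Psi(r_0)$. Lemma \ref{lem:promote}(a), applied along two consecutive passages through the tower $a$, gives $D_\phi(r_0)=O(\epsilon)$. Lemma \ref{lem:promote}(b) then gives $D_\phi(1)=O(\epsilon)$, a contradiction if $C$ is large.

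Thus $r<\theta W$. The points $x_r$ and $y$ share a $k$-level, and the orbit from $x$ to $x_r$ stays in one passage through an $(l-1)$-tower. So $x,y$ lie in the same $(l-1)$-tower, $\sigma_l(x)=\sigma_l(y)$, and $\ell_{l-1}(y)-\ell_{l-1}(x)=r$. Finally, Lemma \ref{lem:promote}(a) gives $D_\phi(r)\leq|I_k|WD_\Phi(r)=O(\epsilon)$.
\end{proof}

\section{Proof of Proposition \ref{prop:balanced}}\label{sec:balanced}

We need three lemmas. Lemma \ref{lem:match} shows that close orbits are, for the most part, exact horizontal translates of each other. It does not control the time lag between them. Lemma \ref{lem:cross} controls the lag when the orbits interlace, and Lemma \ref{lem:spiral} controls it when they do not.

\begin{lem}\label{lem:match}
For every $\eta>0$ there is $\kappa>0$ such that the following holds for each step function $\phi$ with $\|f-\phi\|_1\leq\kappa$ and all large $j$. There are an index $k$ with $H_k\leq\eta H_{j-L_*}$ and a $1/\eta$-separated set $\Lambda\subset\Z$ such that, for any $\kappa$-close $x,y$, there are $t\in\R$ and $G\subset\Z$ satisfying:
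\begin{enumerate}[label=(\alph*)]
\item $G$ omits at most $\eta s$ integers of $[-s,s]$ whenever $H_{j-L_*}\leq s\leq H_j$;
\item for $i\in G$, the points $x_i,y_i$ lie in the same $k$-tower, and
$$\beta_k(y_i)-\beta_k(x_i)=t,\qquad \ell_k(y_i)-\ell_k(x_i)\in\Lambda.$$
\end{enumerate}
\end{lem}

For $i\in G$ we have $x_i+t=y_{i-r}$, where $r=\ell_k(y_i)-\ell_k(x_i)$. We call this point the \emph{partner} of $x_i$. Passing to partners changes times by less than $H_k$. It preserves their order, because it matches passages through $k$-towers one to one and level by level.

\begin{proof}
Choose $L_0$ so that the density in Lemma \ref{lem:windows} is less than $\epsilon_0/8$, and let $\tau=\min(\delta_0/8,1/(L_0+1))$. Apply Proposition \ref{prop:towers} with $\delta$ much smaller than $\eta\tau\epsilon_0$. Put $J=j+2$, and replace $B_l$ by $I$ for $l\geq j-L_*-L$. Since $w_l=o(l)$, we still have $\sum_{l\leq J}w_l\mu(B_l)\leq2\delta J$ for large $j$. Let
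$$Z_k=\Big\{z:\sum_{l=k+1}^{k'}w_l1_{B_l}(z)\leq\tau(k'-k)\text{ for all }k<k'\leq J\Big\}.$$
The Hardy--Littlewood maximal inequality on $\Z$ gives $\sum_{k<J}\mu(I\setminus Z_k)\leq2\delta J/\tau$. So we can choose $k\in[(1-\epsilon_0)J,(1-\epsilon_0/2)J]$ that lies in no exceptional window of length at least $L_0$ and has $\mu(I\setminus Z_k)\leq8\delta/(\tau\epsilon_0)$. For large $j$ we have $H_k\leq\eta H_{j-L_*}$, and $\phi$ is a $k$-step function.

Choose $\epsilon>0$ with $4C\epsilon<\min_{1\leq q\leq1/\eta}D_f(q)$, and take $\kappa$ much smaller than $\eta\epsilon$. Then $\epsilon<D_\phi(1)/C$, and $\Lambda=\{r:D_\phi(r)\leq C\epsilon\}$ is $1/\eta$-separated. Let $G$ be the set of $|i|\leq H_j$ such that $x_i,y_i\in Z_k$ and
$$\frac1N\sum_{i\le q<i+N}|\phi(x_q)-\phi(y_q)|\leq\epsilon\qquad\text{for all }1\le N\leq H_{j-L_*}.$$
The set $Z_k$ is a union of $(j-L_*-1)$-levels. So Lemma \ref{lem:basic}(c) and the maximal inequality give (a). Since $Z_k$ is disjoint from $B_{k+1}$, Proposition \ref{prop:towers} gives all of (b) except that $t$ is independent of $i$.

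Let $i<i'$ be in $G$. Let $v_l$ be the visit vector of the $T_l$-orbit from $\beta_l(y_i)$ to $\beta_l(y_{i'})$, minus the corresponding vector for $x$. The two values of $t$ differ by $\ip{\Omega\lambda^k}{v_k}$, so it suffices to show that $v_k\in K$. We have $|v_J|\leq2$, $|\ip{h^l}{v_l}|\leq2H_l$, and
$$v_{l-1}-A_lv_l=\big(\sigma_l(y_{i'})-\sigma_l(x_{i'})\big)-\big(\sigma_l(y_i)-\sigma_l(x_i)\big).$$
This difference has norm at most $4\|A_l\|$. For $l>k$ it vanishes unless one of the four points lies in $B_l$.

Suppose $v_k\notin K$, and let $k'\leq J$ be maximal with $v_k,\dots,v_{k'}\notin K$. If $k'=J$, the left side of \eqref{eq:cost} for the window $[k,J]$ is at most $\log3+4\tau(J-k)$. So this window is exceptional, which is impossible.

If $k'<J$, one of the four points lies in $B_{k'+1}$. By the definition of $Z_k$ this forces $k'-k\geq L_0$. Subtract from each $v_l$, $k\le l\le k'$, the vector $A_{l+1}\cdots A_{k'+1}v_{k'+1}\in K$. By \ref{R3} and \eqref{eq:eps0}, this changes $\ip{h^l}{v_l}$ by $O(|v_{k'+1}|)=O(2^{J/10})$, which is less than $H_l$. For the new vectors the left side of \eqref{eq:cost} is at most $4\tau(k'+1-k)\leq\delta_0(k'-k)$. So $[k,k']$ is exceptional, again a contradiction.
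\end{proof}

For the segment $\alpha$ from $p$ to $T^gp$, with visit vector $c$, let
$$F_\alpha(z)=\#\{0\leq i<g:T^ip<z\}.$$
Counting the points whose position relative to $z$ is reversed by $T$, we find that for $z$ off the orbit of $p$,
\begin{equation}\label{eq:F}
F_\alpha(Tz)-F_\alpha(z)=(\Omega c)_a+1_{\{p<Tz\}}-1_{\{T^gp<Tz\}},
\end{equation}
where $a$ is the interval containing $z$.

\begin{lem}\label{lem:cross}
Consider a signed sum of at most four orbit segments with total displacement $0$. Suppose it is closed up to a cycle by at most four subintervals of $I$, which together contain at most $R$ points of the segments. Then its total signed length is $O(R+1)$.
\end{lem}

\begin{proof}
Let $F$ be the corresponding signed sum of the $F_\alpha$. It equals $0$ near $0$ and equals the total signed length near $1$. The total visit vector lies in $K$. So by \eqref{eq:F}, along an orbit $F$ changes only on arrival in one of the closing intervals, and then by at most $4$. Off finitely many points, $F$ takes at most $R+4$ values on these intervals. Since orbits are dense, the oscillation of $F$ is at most $4(R+4)$.
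\end{proof}

\begin{lem}\label{lem:spiral}
Assume $T$ has no twins. Let $u$ be a loop with displacement $\delta$ and length $g$, and let $\alpha$ be a segment with displacement $N\delta$, where $N\geq1$. Suppose they share at most an endpoint, and neither has a point in the interior of the arc of the other. Then $\alpha$ has length $Ng$.
\end{lem}

\begin{proof}
Say $\delta>0$, the other case being symmetric. Let $J_u,J_\alpha$ be the two arcs and let $F=F_\alpha-NF_u$. By \eqref{eq:F}, along an orbit $F$ increases by $1$ at each visit to $J_\alpha$, decreases by $N$ at each visit to $J_u$, and is otherwise unchanged. It is constant on the interior of $J_u$. The points of $\alpha$ cut $J_\alpha$ into gaps, on which $F$ takes consecutive values from left to right.

So between successive visits to $J_u$, every orbit visits $J_\alpha$ exactly $N$ times, passing through the same $N$ consecutive gaps in order. By minimality these are all of the gaps. Since $T$ preserves measure, each has length $\delta$. Following an orbit just to the right of $\alpha$, we see that $\alpha$ is a concatenation of $N$ loops with displacement $\delta$. A small horizontal shift makes any one of them disjoint from $u$. As there are no twins, each has length $g$.
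\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:balanced}]
Let $c=10^{-5}$, and call an integer $s$ \emph{rich} if there are at least $cs$ disjoint balanced $s$-connectors. Since $x,y$ lie on one orbit, connectors consisting of a single point show that all large $s$ are rich. Let $s$ be the least rich integer with $s\geq H_m$. We show that this $s$ works.

Define $j$ by $H_{j-1}<s\leq H_j$, and let $X=\{x_i:|i|\leq s\}$ and $Y=\{y_i:|i|\leq s\}$. Apply Lemma \ref{lem:match}, with a small $\eta$, to the pairs $(x,y)$, $(x,T^nx)$ and $(y,T^ny)$. This gives translations $t'$, $t$ and $\tilde t$. Below, $o(1)$ denotes a quantity that tends to $0$ with $\eta$, uniformly in everything else. On each of the four orbits, time is counted from $x$, $y$, $T^nx$ or $T^ny$ respectively.

Suppose $p\in X$ has partners $p+t'$ and $p+t$, the point $p+t'$ has partner $p+t'+\tilde t$, and all four times lie in $[-s,s]$. Then we call these four points \emph{good}, each on its own orbit. For $H_{j-L_*}\leq s'\leq s$, all but $o(s')$ of the points with times in $[-s',s']$ on each orbit are good. A good point $p$ of $X$ or $Y$ has a \emph{label}
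$$r(p)=\ell_k(T^np)-\ell_k(p)\in\Lambda.$$
A connector is \emph{even} if its endpoints are good and have equal labels.

\medskip\noindent
\emph{Step 1: even and balanced connectors.}
Take a connector with good endpoints $p,q$, such that neither it nor its translate by $t$ contains an endpoint of a $k$-level. In a disjoint family, the last condition excludes $O(H_k)=o(H_{j-L_*})$ members. The points $p,q,p+t,q+t$ then share a $k$-level, and $T^np=T^{r(p)}(p+t)$. So the connector is balanced if and only if $T^nq=T^{r(p)}(q+t)$. This holds if and only if $\tilde t=t$ and $r(q)=r(p)$. Since $s$ is rich, we conclude that $\tilde t=t$ and that there are $(c-o(1))s$ disjoint even $s$-connectors.

\medskip\noindent
\emph{Step 2: one even connector gives many.}
Let $V$ be an interval of times of length at least $H_k$. Say that a connector is \emph{over $V$} if its endpoints are good and have times in $V$. The \emph{crossing number} over $V$ of an interval $J\subset I$ is the number of points of the four orbits, with times within $H_k$ of $V$, that lie in $J\cup(J+t)$.

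Take two connectors over $V$, with endpoints $p,q$ and $\bar p,\bar q$. The signed sum of segments
$$(p\to\bar p)-(q\to\bar q)-(p+t\to\bar p+t)+(q+t\to\bar q+t)$$
has displacement $0$ and signed length $(r(\bar p)-r(\bar q))-(r(p)-r(q))$. It is closed up by the two connectors and their translates by $t$. Suppose both crossing numbers are at most $\eta^{-1/2}$ and the first connector is even. By Lemma \ref{lem:cross} and the separation of $\Lambda$, the second is even too. The crossing numbers in a disjoint family sum to $O(|V|)$. We have shown:
\begin{itemize}
\item[$(*)$] If some even connector over $V$ has crossing number $O(1)$, then all but $o(|V|)$ members of any disjoint family of connectors over $V$ are even.
\end{itemize}
By Step 1 and averaging, $(*)$ applies to $V=[-s,s]$. Hence any disjoint family of $s$-connectors has $o(s)$ unbalanced members.

It remains to show that $s\leq H_{m+L_*}$. Suppose not. Then $s-1$ is not rich, so
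\begin{equation}\label{eq:few}
\text{every disjoint family of $s$-connectors has at most $2cs$ members.}
\end{equation}
We will find a rich integer in $[H_m,s)$, which is a contradiction.

\medskip\noindent
\emph{Step 3: two loops.}
Let $E=[-s/50,-s/100]$, and consider the closed gaps between neighboring points of $\{x_i:i\in E\}$. There are $s/100+O(1)$ of them. Discard a gap if
\begin{itemize}
\item one of its endpoints is not good;
\item it meets $Y$, or its translate by $t'$ meets $X$;
\item the interior of that translate contains some $y_i$ with $i$ within $H_k$ of $E$;
\item it is longer than $1000/s$; or
\item on one of the four orbits, the times that are not good have density greater than $\sqrt\eta$ in some subinterval of $[-s,s]$ containing the time of an endpoint.
\end{itemize}
The first and third conditions discard $o(s)$ gaps, and so does the fifth, by the maximal inequality. The second discards at most $8cs+O(1)$ more, by \eqref{eq:few}. The fourth discards at most $s/1000$. So some gap survives.

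Let its endpoints be $x_{i_0}$ and $x_{i_0+g}$, where $0<g\leq s/100$. The segment $u$ between them is a loop, and so is the segment $u'$ between their partners in $Y$. These loops are disjoint and have the same displacement $\delta$. Since $|\delta|\leq1000/s$, Lemma \ref{lem:basic}(b) and \eqref{eq:Lstar} give
\begin{equation}\label{eq:g}
g>H_{j-L_*}\geq H_m.
\end{equation}
By the fifth condition, all but $o(g)$ points of $u$ and of $u'$ are good.

The two curves cut $M$ into pieces $S_1$ and $S_2$. The flow enters $S_1$ only through the arc of $u$, and enters $S_2$ only through the arc of $u'$. So $X$ lies in $S_2$ before $u$ and in $S_1$ after it, while $Y$ lies in $S_1$ before $u'$ and in $S_2$ after it. Along $I$ the points of $u$ and $u'$ alternate, if each arc is counted as one point. Assume that $S_1$ lies to the right of $u$, so that $S_2$ lies to the right of $u'$. The other case is symmetric.

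\medskip\noindent
\emph{Step 4: labels are constant on most cells.}
A \emph{forward cell} is a nonempty intersection of a component of $I\cap\operatorname{int}S_1$ with a component of $(I\cap\operatorname{int}S_2)-t'$. Its \emph{members} are the good points of $X$ in it. Every good point of $X$ after $u$ is a member of a forward cell. With at most two exceptions, the left endpoint of a forward cell is a point of $u$ or of $u'-t'$. These two sets agree up to $o(g)$ points, so there are at most $(1+o(1))g$ forward cells. \emph{Backward cells} are defined with $S_1,S_2$ exchanged. They contain the good points before $u$, and are counted by their right endpoints. The rest of this step applies to either kind.

Let $p$ and a later point $\bar p$ be members of one cell. The curve of the segment $p\to\bar p$ lies in one piece, and the curve of $p+t'\to\bar p+t'$ lies in the other. They are homologous in $M$. By the Mayer--Vietoris sequence, their class is $N$ times the class of $u$ for some integer $N$. Moreover $N\geq1$, because $K$ contains no nonzero nonnegative vector. By Lemma \ref{lem:spiral},
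\begin{equation}\label{eq:prog}
\bar p=p+N\delta=T^{Ng}p .
\end{equation}
Thus a cell has at most one member in any $g$ consecutive times, and so it has $O(s/g)$ members in all.

Take $bg$ consecutive times in $[-s,s]$ on the appropriate side of $u$, where $b=\lfloor s/(2g)\rfloor\geq50$. They give $(1-o(1))bg$ members, with at most $b$ in each cell. So all but $o(g)$ cells have at least $0.9b$ of them, and hence at least $b/2$ pairs of members of the form $p,\,p+\delta$.

For such a pair in a cell $\mathcal C$, let $u^+$ be the segment from $p+t$ to $p+\delta+t$ on the orbit of $T^nx$. Call the pair \emph{spoiled} if
\begin{itemize}
\item the arc of $u^+$ contains a point of that orbit, with time in $[-s,s]$, that is not good;
\item $u^+$ has a point in $\mathcal C+t$ that is not good; or
\item the interval between $p$ and $p+\delta$ has crossing number greater than $\eta^{-1/2}$ over $[-s,s]$.
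\end{itemize}
A point that is not good spoils $O(1)$ pairs, and the intervals in the third condition have disjoint interiors. So there are $o(s)$ spoiled pairs, and all but $o(g)$ cells contain an unspoiled one.

Fix an unspoiled pair. By \eqref{eq:prog}, and because partners keep their order, $u^+$ is a loop. Its length differs from $g$ by $r(p+\delta)-r(p)$. This difference is $0$, by Lemma \ref{lem:cross} applied to $(p\to p+\delta)-u^+$ and by the separation of $\Lambda$. Now let $\bar p$ be any other member of $\mathcal C$. Let $\alpha^+$ run from the end of $u^+$ to $\bar p+t$, or from $\bar p+t$ to the start of $u^+$, according to the order of the times. Neither of $u^+,\alpha^+$ has a point in the interior of the arc of the other. For good points this follows from \eqref{eq:prog}, and for the other points it holds because the pair is unspoiled. By Lemma \ref{lem:spiral}, $\alpha^+$ has the same length as the corresponding segment of $X$. Hence $r(\bar p)=r(p)$.

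The same argument applies to the points $p+t'$ of $Y$, with $u'$ in place of $u$ and $T^ny$ in place of $T^nx$. Here $u'$ also has length $g$, as there are no twins. So for all but $o(g)$ cells, both $r(p)$ and $r(p+t')$ are constant as $p$ ranges over the members.

Call such a cell \emph{typical} if, in addition, it is a backward cell with a member at a time in $[i_0-g,i_0)$, or a forward cell with members at times in both $(i_0+g,i_0+2g]$ and $[0,g)$. Each of these three time intervals contains $(1-o(1))g$ good times, by the choice of $i_0$ and by \eqref{eq:g}, and the corresponding points lie in distinct cells. So all but $o(g)$ cells are typical. The remaining cells have $o(s)$ members in total.

\medskip\noindent
\emph{Step 5: moving connectors to time $i_0$.}
Let $V=[i_0-2g,i_0+3g]$. Take the $(c-o(1))s$ disjoint even connectors from Step 1. Each endpoint has the form $p$ or $p+t'$ with $p\in X$ good. Discard the $o(s)$ connectors for which such a $p$ belongs to a cell that is not typical. In the others, replace each $p$ that is not on $u$ by a member of its cell with time in $[i_0-g,i_0+2g]$. This preserves labels, so we obtain even connectors over $V$.

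Each new connector lies in the union of the old one, a cell, and a translate of a cell by $t'$. Each cell is used $O(s/g)$ times. So the new connectors cover any point of $I$ only $O(s/g)$ times, and their crossing numbers over $V$ sum to $O(s)$. One of them therefore has crossing number $O(1)$, and $(*)$ applies to $V$.

\medskip\noindent
\emph{Step 6: moving connectors to time $0$.}
Each good intermediate point $e$ of $u$ is the left endpoint of a forward cell $\mathcal C_e$. Let $e'$ be the next point of $u'$ to the right of $e$. For $(1-o(1))g$ points $e$, both $\mathcal C_e$ and $\mathcal C_{e'-t'}$ exist and are typical. A member of the first and the partner in $Y$ of a member of the second span a connector. It lies between $e$ and the next point of $u$, so connectors coming from different $e$ are disjoint. Whether it is even does not depend on which members we choose.

Choosing members with times in $(i_0+g,i_0+2g]$ and using Step 5, we see that these connectors are even for all but $o(g)$ points $e$. Choosing members with times in $[0,g)$ instead, we obtain $(1-o(1))g$ disjoint even $2g$-connectors. By Step 1 and \eqref{eq:g}, all but $o(g)$ of them are balanced. So $2g$ is rich. Since $H_m\leq2g<s$, this contradicts the choice of $s$.
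\end{proof}

\end{document}
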